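\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fx}{\mathbf x}
\newcommand{\fy}{\mathbf y}
\newcommand{\fz}{\mathbf z}
\newcommand{\fb}{\mathbf b}
\newcommand{\fd}{\mathbf d}
\newcommand{\fe}{\mathbf e}
\newcommand{\fk}{\mathbf k}
\newcommand{\fv}{\mathbf v}
\newcommand{\fw}{\mathbf w}
\let\eps=\varepsilon
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

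\begin{document}

\title{Antichains, tripods, and forbidden sign patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge 2$ and let $\Sigma$ be a non-empty set of non-zero vectors in $\{-1,0,1\}^n$.
A set $A\subseteq\RR^n$ is called \emph{$\Sigma$-free} if no difference of two of its points
has its vector of signs in $\Sigma$. Antichains and weak antichains are the basic examples.
By the discrete projection inequality of Engel, Mitsis, Pelekis, and Reiher, a $\Sigma$-free
subset of $\{1,\dots,m\}^n$ has $O(m^{n-1})$ points. We determine all $\Sigma$ for which this
order of magnitude is attained and show that there is a polynomial gap below it: either some
hyperplane is $\Sigma$-free, or every $\Sigma$-free subset of the grid has $O(m^{n-1-\eps})$
points, where $\eps>0$ depends only on $n$. A special case is the bound $O(m^{2-\eps})$ for
Stein's tripod packing problem, that is, for $2$-comparable sets of triples, which was left
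open by Gowers and Long. The proof combines the projection inequality with an entropy
argument that turns an $o(1)$ saving from the removal lemma into a power saving.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Sperner's theorem~\cite{Sperner} asserts that no antichain in the power set of an $n$-element
set is larger than a middle layer. One of its oldest extensions~\cite{BTK} replaces
$\{0,1\}^n$ by the grid $[m]^n$, where $[m]=\{1,\dots,m\}$. Here a set $A\subseteq\RR^n$ is an
\emph{antichain} if no two distinct points $\fx,\fy\in A$ satisfy $x_i\le y_i$ for all $i$.
It is a \emph{weak antichain} if no two of its points satisfy $x_i<y_i$ for all $i$.

\begin{theorem}[de Bruijn, Tengbergen, and Kruyswijk]
For all $m,n\ge1$ the points $\fx\in[m]^n$ with $x_1+\dots+x_n=\lfloor n(m+1)/2\rfloor$ form
an antichain of maximum size in $[m]^n$.
\end{theorem}

For fixed $n$, then, the largest antichains have order $m^{n-1}$, and a hyperplane supplies
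one of them. Engel, Mitsis, Pelekis, and Reiher~\cite{EMPR} explained the exponent $n-1$ by
the following \emph{projection inequality}, in which $\pi_i$ denotes the map deleting the
$i$-th coordinate.

\begin{theorem}[Engel, Mitsis, Pelekis, and Reiher]\label{thm:proj}
Every finite weak antichain $A\subseteq\ZZ^n$ satisfies $|A|\le\sum_{i=1}^n|\pi_i(A)|$.
\end{theorem}

They used it to prove that weak antichains in $[0,1]^n$ have $(n-1)$-dimensional Hausdorff
measure at most $n$. Subsequently Janzer sharpened Theorem~\ref{thm:proj} and showed that the
continuous bound is attained by an antichain~\cite{Janzer1,Janzer2}, while Dong and
Mu~\cite{DongMu} proved the conjecture on skewed projections from~\cite{EMPR}. In this
article we ask how special antichains are in reaching the exponent $n-1$.

Whether a set is an antichain depends only on the signs of the differences of its points. For
$\fv\in\RR^n$ write $\sgn(\fv)=(\sgn v_1,\dots,\sgn v_n)$. A \emph{pattern} is a non-zero
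vector $\sigma\in\{-1,0,1\}^n$, and its \emph{support} is $\supp\sigma=\{i\colon\sigma_i\ne0\}$.
Given a non-empty set $\Sigma$ of patterns, we call $A\subseteq\RR^n$ \emph{$\Sigma$-free} if
\[
  \sgn(\fy-\fx)\notin\Sigma\qquad\text{for all }\fx,\fy\in A\,.
\]
Let $f_\Sigma(m)$ be the largest size of a $\Sigma$-free subset of $[m]^n$. Forbidding
$(1,\dots,1)$ gives the weak antichains, and forbidding all non-negative patterns gives the
antichains. The projection inequality yields $f_\Sigma(m)\le nm^{n-1}$ for every $\Sigma$
(see Section~\ref{sec:proj}). This raises two questions.
\begin{enumerate}[label=\upshape({\itshape\arabic*})]
\item For which $\Sigma$ does $f_\Sigma(m)$ have order $m^{n-1}$?
\item If it does not, must the exponent drop below $n-1$?
\end{enumerate}

Already for $n=3$ the second question contains a well-known problem. Two points of $\ZZ^n$
are \emph{$q$-comparable} if one of them is strictly smaller than the other in at least $q$
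coordinates, and a set is $q$-comparable if any two distinct points of it are. Let $T(m)$ be
the largest size of a $2$-comparable subset of $[m]^3$. A set is $2$-comparable precisely when
the \emph{tripods} with corners at its points are disjoint, a tripod being the union of the
three rays leaving its corner in the positive coordinate directions. Estimating $T(m)$ is
Stein's tripod packing problem~\cite{Stein,SteinSzabo}. It also arises as a problem on
monotonic matrices and on triangles in convex point sets~\cite{ADMOS}.

Trivially $T(m)\le m^2$. Tiskin~\cite{Tiskin} proved $T(m)=o(m^2)$, and the triangle removal
lemma with Fox's bounds~\cite{Fox} gives $m^2/\exp(\Omega(\log^*m))$, see Loh~\cite{Loh}. We
are not aware of any better upper bound. Gowers and Long~\cite{GL} showed
$T(m)=\Omega(m^{1.546})$. They also obtained the upper bound $m^{2-\eps}$ for
\emph{$2$-increasing sequences}, that is, under the additional assumption that the triples can
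be listed so that each is smaller than all later ones in at least two coordinates. The same
bound for arbitrary $2$-comparable sets remained open.

Let us call $\Sigma$ \emph{balanced} if some hyperplane of $\RR^n$ is $\Sigma$-free. This is
a finite condition. The hyperplane with normal vector $\nu$ is $\Sigma$-free if and only if
for every $\sigma\in\Sigma$
\begin{equation}\label{eq:bal}
  \text{the numbers $\nu_i\sigma_i$ are not all zero, and no two of them have opposite signs.}
\end{equation}
Indeed, this says exactly that $\nu\cdot\fv\ne0$ whenever $\sgn(\fv)=\sigma$. So one may take
$\nu\in\{-1,0,1\}^n$. Up to reflections of coordinates, the resulting $\Sigma$-free subsets of
$[m]^n$ are products of a layer of some $[m]^t$ with $[m]^{n-t}$. Our main result answers both
questions: these cylinders over antichains are the only reason why the exponent $n-1$ can
occur.

\begin{theorem}\label{thm:main}
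For every $n\ge2$ there are $\eps>0$ and $C>0$ such that the following holds for every
non-empty set $\Sigma$ of patterns and every $m\ge1$.
\begin{enumerate}[label=\upshape({\itshape\alph*})]
\item\label{it:a} If $\Sigma$ is balanced, then $\frac1n m^{n-1}\le f_\Sigma(m)\le nm^{n-1}$.
\item\label{it:b} If $\Sigma$ is not balanced, then $f_\Sigma(m)\le Cm^{n-1-\eps}$.
\end{enumerate}
\end{theorem}

Applying this to the set of all patterns which a given set avoids, we obtain a statement about
arbitrary subsets of the grid.

\begin{corollary}
If $A\subseteq[m]^n$ has more than $Cm^{n-1-\eps}$ points, then there is a hyperplane $H$
through the origin such that for every $\fv\in H$ there are $\fx,\fy\in A$ with
$\sgn(\fy-\fx)=\sgn(\fv)$.
\end{corollary}

Write $\fe_1,\dots,\fe_n$ for the unit vectors. A $2$-comparable subset of $[m]^3$ avoids the
patterns $\fe_i$ and $\fe_i-\fe_j$ for $i\ne j$. For these patterns~\eqref{eq:bal} asks for
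three non-zero numbers of pairwise opposite signs, so part~\ref{it:b} applies.

\begin{corollary}\label{cor:tripod}
There is an absolute constant $\eps>0$ such that $T(m)=O(m^{2-\eps})$. More generally, if
$2\le q<n$, then every $q$-comparable subset of $[m]^n$ has $O(m^{n-q+1-\eps})$ points.
\end{corollary}

For the second statement, fix the last $n-q-1$ coordinates. Any two of the remaining points
have $2$-comparable projections to the first three coordinates, so there are at most $T(m)$
of them.

The proof of Theorem~\ref{thm:main} has two stages. Using the projection inequality we reduce
it to one family of conditions, defining what we call \emph{twisted sets}. We then show that a
twisted set with nearly the maximal exponent would give rise to twisted sets of constant
density in arbitrarily large grids, which the removal lemma forbids.

Several ingredients have precedents. The removal lemma is applied as in~\cite{Loh}
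and~\cite{Solymosi}. Comparing an extremal set with its parts in smaller boxes is also the
starting point of Gowers and Long~\cite{GL}. Contracting a grid into blocks is the method of
Marcus and Tardos~\cite{MT}, and optimising an entropy functional is in the spirit
of~\cite{GGMT}. The main new step is to extract from the blocks a set that is again twisted
and whose density does not depend on the number of blocks.

\subsection*{Organisation}
Section~\ref{sec:proj} extends the projection inequality to arbitrary patterns and proves
Theorem~\ref{thm:main}\ref{it:a}. Section~\ref{sec:twist}, which is the core of the article,
establishes the power saving for twisted sets; it begins with an outline in
Subsection~\ref{subsec:over}. In Section~\ref{sec:main} we deduce
Theorem~\ref{thm:main}\ref{it:b}, and Section~\ref{sec:conc} lists some open problems.

\section{The projection inequality for patterns}\label{sec:proj}

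The proof of Theorem~\ref{thm:proj} in~\cite{EMPR} removes extreme points in one coordinate
direction after another. We need the following form of that argument.

\begin{lemma}\label{lem:peel}
Let $A\subseteq\ZZ^n$ be finite and $\sigma\in\{-1,0,1\}^n$. There is a set $A'\subseteq A$
with
\[
  |A\setminus A'|\le\sum_{i\in\supp\sigma}|\pi_i(A)|
\]
such that for every $\fx\in A'$ some $\fy\in A$ satisfies $\sgn(\fy-\fx)=\sigma$.
\end{lemma}

\begin{proof}
Let $\supp\sigma=\{i_1,\dots,i_t\}$ and $A_0=A$. For $j\in[t]$ obtain $A_j$ from $A_{j-1}$ by
deleting, in every non-empty fibre of $\pi_{i_j}$, the point that maximises
$\sigma_{i_j}x_{i_j}$. This deletes at most $|\pi_{i_j}(A)|$ points. From any point of $A_j$
we can reach a point of $A_{j-1}$ by adding a positive multiple of $\sigma_{i_j}\fe_{i_j}$.
Doing so for $j=t,\dots,1$ shows that $A'=A_t$ is as required.
\end{proof}

If $\sigma$ is a pattern and $A$ is $\{\sigma\}$-free, then $A'$ is empty. Hence
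\begin{equation}\label{eq:upper}
  |A|\le nm^{n-1}\qquad\text{for every $\{\sigma\}$-free set }A\subseteq[m]^n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{it:a}]
The upper bound is~\eqref{eq:upper}. For the lower bound take $\nu\in\{-1,0,1\}^n$
satisfying~\eqref{eq:bal} for all $\sigma\in\Sigma$. The function $\fx\mapsto\nu\cdot\fx$
takes at most $nm$ values on $[m]^n$, and each of its level sets is $\Sigma$-free.
\end{proof}

\section{Twisted sets}\label{sec:twist}

\subsection{Overview}\label{subsec:over}

Throughout this section we fix an integer $r\ge2$ and signs $\eta_1,\dots,\eta_r\in\{-1,1\}$
with
\begin{equation}\label{eq:odd}
  \eta_1\cdots\eta_r=-1\,.
\end{equation}
Indices of coordinates are taken modulo $r$.

\begin{dfn}
A set $A\subseteq\ZZ^r$ is \emph{twisted} if for every $i\in[r]$ any two distinct points
$\fx,\fy\in A$ that agree outside the coordinates $i$ and $i+1$ satisfy
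\[
  \eta_i(x_i-y_i)(x_{i+1}-y_{i+1})<0\,.
\]
\end{dfn}

Thus every plane spanned by the directions $\fe_i$ and $\fe_{i+1}$ meets $A$ in a strictly
monotone chain, whose orientation is prescribed by $\eta_i$. In particular, all projections
$\pi_i$ are injective on $A$. Subsets and translates of twisted sets are twisted. For $r=3$
and $\eta_1=\eta_2=\eta_3=-1$ the twisted sets are exactly the $2$-comparable sets. Our goal
is the following special case of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:twist}
There are $\eps_r>0$ and $C_r>0$, depending only on $r$, such that every twisted set
$A\subseteq[m]^r$ satisfies $|A|\le C_rm^{r-1-\eps_r}$.
\end{prop}

For $r=2$ a twisted set has at most one point, so we assume $r\ge3$ from now on.
Condition~\eqref{eq:odd} enters only through the following qualitative estimate.

\begin{lemma}\label{lem:dense}
For every $c>0$ there is $K_0=K_0(r,c)$ such that for $K\ge K_0$ every twisted subset of
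$[K]^r$ has fewer than $cK^{r-1}$ points.
\end{lemma}

To amplify this, one would like to cut the grid into $K^r$ cells and apply the lemma to the
occupied cells. There are two obstacles. The occupied cells need not form a twisted set,
because a plane of cells contains many different chains. Moreover, these chains may be so
steep or so flat that they look parallel to an axis. We deal with both by first passing to an
optimal random point of the set.

Logarithms are to base $2$, and $H$ and $I$ denote Shannon entropy and mutual information. A
\emph{configuration} is a pair $(X,\fk)$, where $\fk=(k_1,\dots,k_r)$ is a vector of
non-negative integers and $X=(X_1,\dots,X_r)$ is a random point of
$\prod_i\{0,\dots,2^{k_i}-1\}$ whose support is twisted. Let $\Gamma_i$ be obtained from $X$
by deleting the coordinates $i$ and $i+1$; it specifies the chain of the $i$-th kind on which
$X$ lies. Given $\Gamma_i$, either of $X_i$ and $X_{i+1}$ determines $X$. Therefore
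$H(X\mid\Gamma_i)\le\min\{k_i,k_{i+1}\}$ and
\begin{equation}\label{eq:R}
  R_i:=\tfrac12(k_i+k_{i+1})-H(X\mid\Gamma_i)\ge\tfrac12|k_i-k_{i+1}|\,.
\end{equation}
We use the weights
\[
  \lambda_1=\dots=\lambda_{r-1}=4r\qquad\text{and}\qquad\lambda_r=1\,,
\]
whose sum is at most $4r^2$. For an integer $s\ge1$ put
\[
  \gamma=\frac{r-1+1/s}{r}\le1\qquad\text{and}\qquad
  \Psi_s(X,\fk)=\gamma\sum_{i=1}^rk_i-H(X)-\sum_{i=1}^r\lambda_iR_i\,.
\]
The configuration $(X,\fk)$ is \emph{$s$-optimal} if $\Psi_s(X',\fk')\le\Psi_s(X,\fk)$ for
every configuration $(X',\fk')$ with $k_i'\le k_i$ for all $i$.

For $0\le t\le k_i$ the \emph{leading $t$ digits} of $X_i$ are the number
$\lfloor X_i/2^{k_i-t}\rfloor$. When $\min_ik_i\ge s$, we write $D_i$ for the leading $s$
digits of $X_i$ and call $D=(D_1,\dots,D_r)$ the \emph{cell} of $X$. Let $G_i$ be obtained
from $D$ by deleting the coordinates $i$ and $i+1$. Notice that $G_i$ is a function of $D$ and
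also a function of $\Gamma_i$.

The next lemma says that the cell of an optimal configuration behaves like a uniform point of
a dense twisted set. It is essential that the constant does not depend on $s$.

\begin{lemma}\label{lem:opt}
There is a constant $M=M(r)$ such that for every $s\ge1$, every $s$-optimal configuration
$(X,\fk)$ with $\min_ik_i\ge s$, and every $i\in[r]$ we have
\[
  H(D)\ge(r-1)s-M\,,\qquad H\bigl(D\mid\pi_i(D)\bigr)\le M\,,\qquad
  I(D;\Gamma_i\mid G_i)\le M\,.
\]
\end{lemma}

Our last lemma converts such entropy estimates into an actual twisted set.

\begin{lemma}\label{lem:round}
For every configuration $(X,\fk)$ with $\min_ik_i\ge s$ there is a twisted set
$B\subseteq\{0,\dots,2^s-1\}^r$ with
\[
  \log|B|\ge H(D)-\sum_{i=1}^rH\bigl(D\mid\pi_i(D)\bigr)-\sum_{i=1}^rI(D;\Gamma_i\mid G_i)\,.
\]
\end{lemma}

These three lemmas are proved in the three subsections that follow. First we derive the
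proposition from them.

\begin{proof}[Proof of Proposition~\ref{prop:twist} assuming
Lemmas~\ref{lem:dense}--\ref{lem:round}]
Let $M$ be given by Lemma~\ref{lem:opt}, put $c=2^{-(2r+1)M}$, and fix $s\ge1$ with
$2^s\ge K_0(r,c)$. An $s$-optimal configuration with $\min_ik_i\ge s$ would, by
Lemmas~\ref{lem:opt} and~\ref{lem:round}, yield a twisted set of at least $c\,2^{(r-1)s}$
points in a grid of side $2^s$. This contradicts Lemma~\ref{lem:dense}. So every $s$-optimal
configuration has some $k_j<s$.

Consider such a configuration and set $V=\sum_{i=1}^{r-1}|k_i-k_{i+1}|$. Then $k_i\le s+V$ for
all $i$, and~\eqref{eq:R} gives
\[
  \Psi_s(X,\fk)\le r(s+V)-2rV\le rs\,.
\]
For every $L$ the function $\Psi_s$ attains a maximum among the configurations with
$\max_ik_i\le L$, because they form a finite union of compact simplices on which $\Psi_s$ is
continuous. A maximiser is $s$-optimal. Consequently,
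\begin{equation}\label{eq:Psi}
  \Psi_s(X,\fk)\le rs\qquad\text{for every configuration }(X,\fk)\,.
\end{equation}

Now let $A\subseteq[m]^r$ be a non-empty twisted set and $L=\lceil\log m\rceil$. Since $\pi_1$
is injective on $A$, we can write $|A|=2^{(r-1)L-a}$ with $a\ge0$. Let $X$ be uniformly
distributed on $A-(1,\dots,1)$ and $\fk=(L,\dots,L)$. We have
\[
  H(X\mid\Gamma_i)=H(X)-H(\Gamma_i)\ge H(X)-(r-2)L=L-a\,,
\]
so $R_i\le a$ for all $i$. Hence $\Psi_s(X,\fk)\ge L/s-4r^2a$, and~\eqref{eq:Psi} shows
\[
  a\ge\frac{L}{4r^2s}-\frac{s}{4r}\,.
\]
As $2^L<2m$, the proposition follows with $\eps_r=1/(4r^2s)$.
\end{proof}

\subsection{Dense twisted sets}

We use the hypergraph removal lemma of Gowers~\cite{Gowers} and of Nagle, R\"odl, Schacht, and
Skokan~\cite{NRS,RS}. The case $r=3$, which is all that Corollary~\ref{cor:tripod} requires,
is the triangle removal lemma of Ruzsa and Szemer\'edi~\cite{RuSz}. A \emph{simplex} in an
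$(r-1)$-uniform hypergraph is a set of $r$ vertices all of whose $(r-1)$-subsets are edges.

\begin{theorem}\label{thm:removal}
For every $r\ge3$ and $\alpha>0$ there is $\beta>0$ with the following property. If an
$(r-1)$-uniform hypergraph on $N$ vertices has at most $\beta N^r$ simplices, then all of them
can be destroyed by deleting at most $\alpha N^{r-1}$ edges.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
Let $B\subseteq[K]^r$ be twisted. Take $r$ disjoint copies of $[K]$ as vertex classes. For
every $\fx\in B$ and $i\in[r]$ regard $\pi_i(\fx)$ as an edge with one vertex in each class
except the $i$-th. The simplices of this hypergraph correspond to the points $\fb\in[K]^r$
with $\pi_i(\fb)\in\pi_i(B)$ for all $i$.

We claim that every such $\fb$ lies in $B$. Otherwise there are non-zero integers
$t_1,\dots,t_r$ with $\fb+t_i\fe_i\in B$ for all $i$. Comparing $\fb+t_i\fe_i$ with
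$\fb+t_{i+1}\fe_{i+1}$ we obtain $\eta_it_it_{i+1}>0$. The product of these $r$ inequalities
contradicts~\eqref{eq:odd}.

So there are exactly $|B|\le K^{r-1}$ simplices. They are edge-disjoint, because the
projections are injective on $B$. Given $\alpha>0$, Theorem~\ref{thm:removal} therefore yields
$|B|\le\alpha(rK)^{r-1}$ for all sufficiently large $K$. It remains to take
$\alpha<c/r^{r-1}$.
\end{proof}

\subsection{Optimal configurations}

In this subsection $(X,\fk)$ is an $s$-optimal configuration with $\min_ik_i\ge s$. The
constants implied by $O(1)$ depend only on $r$. Optimality will be used in the following form.

\begin{fact}\label{fact:test}
Let $Y$ be a function of $X$, and let $s_1,\dots,s_r\in\{0,\dots,s\}$ be functions of $Y$ such
that $Y$ determines the leading $s_i$ digits of $X_i$ for every $i$. Then
\begin{equation}\label{eq:test}
  H(Y)+\sum_{i=1}^r\lambda_i\Bigl(\tfrac12\EE(s_i+s_{i+1})-H(Y\mid\Gamma_i)\Bigr)
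  \le(r-1)s+1\,.
\end{equation}
\end{fact}

\begin{proof}
Conditioned on a value of $Y$, the point $X$ lies in a box with side lengths $2^{k_i-s_i}$.
After a translation we thus obtain a configuration with the vector $\fk-(s_1,\dots,s_r)$.
Since $Y$ is a function of $X$, we have
\[
  H(X\mid Y)=H(X)-H(Y)\qquad\text{and}\qquad
  H(X\mid\Gamma_i,Y)=H(X\mid\Gamma_i)-H(Y\mid\Gamma_i)\,.
\]
Hence the average of $\Psi_s$ over these conditioned configurations equals $\Psi_s(X,\fk)$
plus the left side of~\eqref{eq:test} minus $\gamma\sum_i\EE s_i$. By optimality this average
is at most $\Psi_s(X,\fk)$. Finally, $\gamma\sum_i\EE s_i\le\gamma rs=(r-1)s+1$.
\end{proof}

Next, a monotone chain meets only few boxes.

\begin{fact}\label{fact:chain}
Let $P$ be a set of points in the support of $X$ that agree outside the coordinates $i$ and
$i+1$. Suppose that on $P$ the leading $a$ digits of the $i$-th coordinate take at most $p$
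values, and the leading $b$ digits of the $(i+1)$-st coordinate take at most $q$ values. Then
the pair of these two numbers takes fewer than $p+q$ values on $P$.
\end{fact}

\begin{proof}
List $P$ by increasing $i$-th coordinate. Both numbers vary monotonically along this list, so
they change at most $p-1$ and $q-1$ times, respectively.
\end{proof}

We measure how steep or flat the chains of the first $r-1$ kinds are by
\[
  \Delta=\max\bigl\{s-H(D_j\mid\Gamma_i)\colon i\in[r-1]\text{ and }j\in\{i,i+1\}\bigr\}\ge0\,.
\]

\begin{fact}\label{fact:tri}
For every $\ell\in[r]$ we have $H(D)\ge H\bigl(\pi_\ell(D)\bigr)\ge(r-1)(s-\Delta)$.
\end{fact}

\begin{proof}
Apply the chain rule to the coordinates of $\pi_\ell(D)$ in the order
\[
  D_1,\dots,D_{\ell-1},\;D_r,D_{r-1},\dots,D_{\ell+1}\,.
\]
If $j<\ell$, then all entries preceding $D_j$ are determined by $\Gamma_j$. If $j>\ell$, then
they are determined by $\Gamma_{j-1}$. In both cases the index of $\Gamma$ lies in $[r-1]$, so
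$D_j$ contributes at least $s-\Delta$.
\end{proof}

The key point is that $\Delta$ is bounded. Where a chain is steep, one can improve the
configuration by subdividing the coordinates on one side of it more finely than those on the
other side. This affects only one further kind of chain, namely the $r$-th, which is why that
kind was given a small weight.

\begin{lemma}\label{lem:Delta}
We have $\Delta=O(1)$.
\end{lemma}

\begin{proof}
Choose $i\in[r-1]$ and $j\in\{i,i+1\}$ with $\Delta=s-H(D_j\mid\Gamma_i)$. Let $Q$ be the
conditional probability, given $\Gamma_i$, of the value that $D_j$ actually takes. Thus $Q$ is
a function of $X$ and $\EE\log Q=-H(D_j\mid\Gamma_i)$. Put
\[
  Z=\max\bigl\{0,\lfloor\log(2^sQ)\rfloor\bigr\}\in\{0,\dots,s\}
  \qquad\text{and}\qquad t=\EE Z\,.
\]
Since $Z\ge s+\log Q-1$, we have
\begin{equation}\label{eq:t}
  \Delta\le t+1\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:few}
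  \text{given $\Gamma_i$ and $Z$, the variable $D_j$ takes at most $2^{s-Z}$ values.}
\end{equation}
This is trivial for $Z=0$. For $Z\ge1$ it holds because each of these values has probability
at least $2^{Z-s}$ given $\Gamma_i$.

Let $S$ be that one of the two sets $\{1,\dots,i\}$ and $\{i+1,\dots,r\}$ which contains $j$.
Set $s_\ell=s$ for $\ell\in S$ and $s_\ell=s-Z$ for $\ell\notin S$. Let $Y$ consist of $Z$ and
of the leading $s_\ell$ digits of $X_\ell$ for all $\ell\in[r]$. We shall estimate the terms
of~\eqref{eq:test} for this $Y$.

Put $u=H(Z)+1$. By Fact~\ref{fact:chain}, given $\Gamma_\ell$ and $Z$ the variable $Y$ takes
at most $2^{s_\ell}+2^{s_{\ell+1}}$ values. Hence
\[
  H(Y\mid\Gamma_\ell)\le u+\EE\max\{s_\ell,s_{\ell+1}\}\qquad\text{for every }\ell\in[r]\,.
\]
For $\ell=i$, Fact~\ref{fact:chain} and~\eqref{eq:few} give the better bound
$H(Y\mid\Gamma_i)\le u+s-t$. If $\ell\notin\{i,r\}$, then $s_\ell=s_{\ell+1}$. If
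$\ell\in\{i,r\}$, then one of these two numbers is $s$ and the other one is $s-Z$. Altogether,
\[
  \tfrac12\EE(s_\ell+s_{\ell+1})-H(Y\mid\Gamma_\ell)\ge
  \begin{cases}
    t/2-u &\text{if }\ell=i,\\
    -t/2-u &\text{if }\ell=r,\\
    -u &\text{otherwise.}
  \end{cases}
\]
Furthermore, $Y$ determines all but at most $(r-1)Z$ binary digits of $D$. So
Fact~\ref{fact:tri} and~\eqref{eq:t} yield
\[
  H(Y)\ge H(D)-H(D\mid Y)\ge(r-1)(s-\Delta)-(r-1)t\ge(r-1)s-(r-1)(2t+1)\,.
\]
Substituting these estimates into~\eqref{eq:test} we obtain
\[
  (4r-1)\frac t2-4r^2u-(r-1)(2t+1)\le1\,,
\]
that is, $\frac32t\le r+4r^2u$. A non-negative integer random variable with mean $t$ has
entropy at most $\log\bigl(e(t+1)\bigr)$, since the geometric distribution maximises the
entropy. Therefore
\[
  \tfrac32t\le r+4r^2\log\bigl(2e(t+1)\bigr)\,.
\]
This bounds $t$ in terms of $r$ alone, and~\eqref{eq:t} completes the proof.
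\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:opt}]
By Fact~\ref{fact:tri} and Lemma~\ref{lem:Delta},
\begin{equation}\label{eq:low}
  H(D)\ge H\bigl(\pi_i(D)\bigr)\ge(r-1)s-O(1)\qquad\text{for every }i\in[r]\,.
\end{equation}
Fact~\ref{fact:test} with $Y=D$ and $s_1=\dots=s_r=s$ gives
\[
  H(D)+\sum_{i=1}^r\lambda_i\bigl(s-H(D\mid\Gamma_i)\bigr)\le(r-1)s+1\,.
\]
By Fact~\ref{fact:chain} each difference $s-H(D\mid\Gamma_i)$ is at least $-1$. In view
of~\eqref{eq:low} and $\lambda_i\ge1$, we conclude that
\begin{equation}\label{eq:up}
  H(D)\le(r-1)s+O(1)\qquad\text{and}\qquad H(D\mid\Gamma_i)\ge s-O(1)
  \quad\text{for every }i\in[r]\,.
\end{equation}
Now~\eqref{eq:low} and~\eqref{eq:up} imply
$H\bigl(D\mid\pi_i(D)\bigr)=H(D)-H\bigl(\pi_i(D)\bigr)=O(1)$. Finally,
$H(G_i)\ge H\bigl(\pi_i(D)\bigr)-s\ge(r-2)s-O(1)$. As $G_i$ is determined by $D$ and also by
$\Gamma_i$, it follows that
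\[
  I(D;\Gamma_i\mid G_i)=H(D)-H(G_i)-H(D\mid\Gamma_i)\le O(1)\,. \qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

The idea is to let one random chain represent each plane of cells, and one random cell
represent each line of cells.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Make the following random choices, all of them independently.
\begin{enumerate}[label=\upshape({\itshape\roman*})]
\item For every $i\in[r]$ and every possible value $g$ of $G_i$, choose a value
  $\zeta_i(g)$ according to the distribution of $\Gamma_i$ given $G_i=g$.
\item For every $i\in[r]$ and every possible value $h$ of $\pi_i(D)$, choose a value
  $\xi_i(h)$ according to the distribution of $D$ given $\pi_i(D)=h$.
\end{enumerate}
For a possible value $\fd$ of $D$ let $g_i(\fd)$ be the corresponding value of $G_i$. Let $B$
be the set of those $\fd$ which satisfy, for all $i\in[r]$,
\begin{equation}\label{eq:B}
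  \PP\bigl(D=\fd\text{ and }\Gamma_i=\zeta_i(g_i(\fd))\bigr)>0
  \qquad\text{and}\qquad\xi_i\bigl(\pi_i(\fd)\bigr)=\fd\,.
\end{equation}
Here the probability refers to $X$, the choices being fixed.

We first check that $B$ is always twisted. Let $\fd,\fd'\in B$ be distinct and agree outside
the coordinates $i$ and $i+1$. The second condition in~\eqref{eq:B} makes all projections
injective on $B$, so $d_i\ne d_i'$ and $d_{i+1}\ne d_{i+1}'$. Since $g_i(\fd)=g_i(\fd')$, the
first condition provides points $\fx$ and $\fx'$ in the support of $X$ which lie in the cells
$\fd$ and $\fd'$ and agree outside the coordinates $i$ and $i+1$. The differences $d_i-d_i'$
and $d_{i+1}-d_{i+1}'$ have the same signs as $x_i-x_i'$ and $x_{i+1}-x_{i+1}'$, respectively.
Thus $\eta_i(d_i-d_i')(d_{i+1}-d_{i+1}')<0$, as required.

It remains to estimate the expected size of $B$. Write $p(\fd)=\PP(D=\fd)$, and let $w_i(\fd)$
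and $v_i(\fd)$ be the probabilities that the random choices satisfy the first and the second
condition in~\eqref{eq:B}. Then $v_i(\fd)=\PP\bigl(D=\fd\mid\pi_i(D)=\pi_i(\fd)\bigr)$, whence
\[
  \EE\log\frac1{v_i(D)}=H\bigl(D\mid\pi_i(D)\bigr)\,.
\]
Next, fix $i$ and let $\mu_\fd$ and $\mu'_\fd$ be the distributions of $\Gamma_i$ given
$D=\fd$ and given $G_i=g_i(\fd)$, respectively. The number $w_i(\fd)$ is the
$\mu'_\fd$-measure of the support of $\mu_\fd$. So Jensen's inequality gives
\[
  \log\frac1{w_i(\fd)}\le\sum_{\zeta\colon\mu_\fd(\zeta)>0}
  \mu_\fd(\zeta)\log\frac{\mu_\fd(\zeta)}{\mu'_\fd(\zeta)}\,.
\]
Since $G_i$ is a function of $D$, averaging over $\fd$ with the weights $p(\fd)$ yields
\[
  \EE\log\frac1{w_i(D)}\le I(D;\Gamma_i\mid G_i)\,.
\]
By the independence of the choices, the expected size of $B$ is
\[
  \sum_\fd\prod_{i=1}^rw_i(\fd)v_i(\fd)=\EE\,\frac{\prod_{i=1}^rw_i(D)v_i(D)}{p(D)}\,.
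\]
By Jensen's inequality once more, the logarithm of this number is at least
\[
  H(D)-\sum_{i=1}^rH\bigl(D\mid\pi_i(D)\bigr)-\sum_{i=1}^rI(D;\Gamma_i\mid G_i)\,.
\]
Some outcome of the choices gives a set $B$ of at least the expected size.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

For a pattern $\sigma$ and $J\subseteq[n]$ let $\sigma^J$ be obtained from $\sigma$ by
replacing all entries outside $J$ with zeros. Our task is to pass from the given patterns to
patterns with supports of size two. The following consequence of the projection inequality
does this at a polynomial cost in the density.

\begin{lemma}\label{lem:thin}
Let $\tau$ be a pattern and let $i,j\in\supp\tau$ be distinct. Suppose that $A\subseteq[m]^n$
is $\{\tau\}$-free, that $\pi_i$ is injective on $A$, and that $|A|=\rho m^{n-1}>0$. Then $A$
has a $\{\tau^{\{i,j\}}\}$-free subset of size at least $\frac{\rho^2}{6n}m^{n-1}$.
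\end{lemma}

\begin{proof}
By injectivity $\rho\le1$, so $h=\lceil2n/\rho\rceil$ is at most $3n/\rho$. Write
$\fx\prec\fy$ if $\sgn(\fy-\fx)=\tau^{\{i,j\}}$. This is a strict partial order on $A$. The
\emph{depth} of $\fx\in A$ is the largest $t$ for which there is a chain
$\fx=\fx^{0}\prec\fx^{1}\prec\dots\prec\fx^{t}$ in $A$.

Let $U$ be the set of points of depth at least $h$. For every $\fx\in U$ choose
$\fx^+\in A$ with $\fx\prec\fx^+$ and $\tau_i(x_i^+-x_i)\ge h$. Then
\[
  W=\bigl\{\fx+t\tau_i\fe_i\colon\fx\in U\text{ and }t\in\{0,\dots,h\}\bigr\}
\]
is a subset of $[m]^n$, and $|W|=(h+1)|U|$ because $\pi_i$ is injective on $A$.

We claim that $W$ is $\{\tau\}$-free. Suppose that $\fw,\fw'\in W$ arise from $\fx,\fy\in U$,
respectively, and that $\sgn(\fw'-\fw)=\tau$. In the decomposition
\[
  \fy^+-\fx=(\fy^+-\fw')+(\fw'-\fw)+(\fw-\fx)
\]
every non-zero entry of the first and of the last summand has the same sign as the
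corresponding entry of $\tau$. Hence $\sgn(\fy^+-\fx)=\tau$, which is impossible as
$\fx,\fy^+\in A$.

Now~\eqref{eq:upper} gives $|U|\le nm^{n-1}/(h+1)\le|A|/2$. So at least $|A|/(2h)$ points of
$A\setminus U$ have the same depth, and no two of them are related by $\prec$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{it:b}]
Suppose that $\Sigma$ is not balanced, and let $A\subseteq[m]^n$ be a non-empty $\Sigma$-free
set. We proceed in three steps.

\medskip

{\bf Part I.} We first make some projections injective and remove the other coordinates from
the patterns. Put $\kappa=2n3^n$. Start with $A_1=A$ and $J=\varnothing$. As long as some
$i\notin J$ satisfies $|\pi_i(A_1)|>|A_1|/\kappa$, keep only one point of $A_1$ in each fibre
of $\pi_i$, and add $i$ to $J$. This stops after at most $n$ steps. At that moment
$|A_1|\ge|A|/\kappa^n$, the projections $\pi_i$ with $i\in J$ are injective on $A_1$, and
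\[
  |\pi_i(A_1)|\le|A_1|/\kappa\qquad\text{for all }i\notin J\,.
\]

For every $\sigma\in\Sigma$ apply Lemma~\ref{lem:peel} to $A_1$ and $\sigma-\sigma^J$, and let
$A_2$ be the intersection of the resulting sets. Each application discards at most
$n|A_1|/\kappa$ points and $|\Sigma|<3^n$, so
\begin{equation}\label{eq:A2}
  |A_2|\ge\frac{|A_1|}2\ge\frac{|A|}{2\kappa^n}>0\,.
\end{equation}
Suppose that $\fx,\fy\in A_2$, not necessarily distinct, satisfy $\sgn(\fy-\fx)=\sigma^J$ for
some $\sigma\in\Sigma$. There is $\fz\in A_1$ with $\sgn(\fz-\fy)=\sigma-\sigma^J$, and then
$\sgn(\fz-\fx)=\sigma$, a contradiction. Taking $\fx=\fy$ we see that $\sigma^J\ne0$. Thus for
every $\sigma\in\Sigma$ the vector $\sigma^J$ is a pattern and $A_2$ is $\{\sigma^J\}$-free.

\medskip

{\bf Part II.} Next we find a cycle of patterns. Form a multigraph on the vertex set $J$ as
follows. For every $\sigma\in\Sigma$ and every pair of distinct $i,j\in\supp\sigma^J$, join
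$i$ and $j$ by an edge carrying the sign $\sigma_i\sigma_j$. We claim that along some cycle,
possibly consisting of two parallel edges, the product of the signs is $-1$.

This is the usual balance criterion for signed graphs~\cite{Harary}. Working along a spanning
forest, choose $\nu_i\in\{-1,1\}$ for $i\in J$ such that every edge $ij$ of the forest has the
sign $\nu_i\nu_j$. If there is no cycle as claimed, then the same holds for all other edges.
So for every $\sigma\in\Sigma$ the number $\nu_i\sigma_i$ is the same for all $i$ in the
non-empty set $\supp\sigma^J$. Setting $\nu_i=0$ for $i\notin J$ we obtain a vector
satisfying~\eqref{eq:bal} for all $\sigma\in\Sigma$. This contradicts the assumption that
$\Sigma$ is not balanced.

After permuting the coordinates we may assume that the cycle visits $1,\dots,r$ in this order,
where $2\le r\le n$. Let $\eta_i$ be the sign of its edge from $i$ to $i+1$, with indices
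modulo $r$. Then~\eqref{eq:odd} holds.

\medskip

{\bf Part III.} Finally we extract a twisted set. Write $|A_2|=\rho m^{n-1}$, where $\rho\le1$
since $J\ne\varnothing$. Each edge of the cycle stems from some $\sigma\in\Sigma$. We apply
Lemma~\ref{lem:thin} once for each edge, with $\tau=\sigma^J$ and the two ends of the edge,
always to the set obtained in the previous step. Its hypotheses are inherited by subsets of
$A_2$. After these $r$ steps we arrive at a set $A_3\subseteq A_2$ with
\[
  |A_3|\ge\Bigl(\frac{\rho}{6n}\Bigr)^{2^n}m^{n-1}\,.
\]
Let $i\in[r]$, and let $\fx,\fy\in A_3$ be distinct points that agree outside the two ends $i$
and $i+1$ of the $i$-th edge. As both ends lie in $J$, the two points differ in both of these
coordinates. By the construction of $A_3$, the product $(x_i-y_i)(x_{i+1}-y_{i+1})$ does not
have the sign $\eta_i$. Consequently, fixing the last $n-r$ coordinates in $A_3$ always leaves
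a twisted subset of $[m]^r$.

Proposition~\ref{prop:twist} now gives $|A_3|\le C_rm^{n-1-\eps_r}$, and therefore
\[
  \rho\le6n\bigl(C_rm^{-\eps_r}\bigr)^{2^{-n}}.
\]
Together with~\eqref{eq:A2} this proves the theorem with
$\eps=2^{-n}\min\{\eps_2,\dots,\eps_n\}$.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

\subsection{The value of the exponent}

Our constant $\eps$ is effective, but it is inherited from the removal lemma and is extremely
small. For tripods it leaves a wide gap to the lower bound $\Omega(m^{1.546})$ of~\cite{GL},
and we do not determine the true exponent. Since Lemma~\ref{lem:dense} is used for a single
density $c$, any better quantitative form of that lemma would improve $\eps$ directly. We also
do not know whether the gap has to shrink as the dimension grows.

\begin{problem}
Does Theorem~\ref{thm:main} hold with a constant $\eps>0$ that is independent of $n$?
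\end{problem}

\subsection{Configurations of three points}

Theorem~\ref{thm:main} does not extend to forbidden order types of three points. Consider the
subsets of $[m]^3$ that have injective projections and contain no three points
$\fb+t_1\fe_1$, $\fb+t_2\fe_2$, $\fb+t_3\fe_3$ with $t_1t_2t_3\ne0$. The proof of
Lemma~\ref{lem:dense} shows that they have $o(m^2)$ points. On the other hand, the
construction of Ruzsa and Szemer\'edi~\cite{RuSz} yields such sets with $m^{2-o(1)}$ points.
So the monotonicity of the chains, which we exploited in Fact~\ref{fact:chain} and
Lemma~\ref{lem:round}, cannot be dispensed with.

\subsection{Higher codimension}

If $\Sigma$ contains all patterns with at least $t$ zero entries, then any $t$ coordinates
determine a point of a $\Sigma$-free set, whence $f_\Sigma(m)\le m^t$.

\begin{problem}
Let $t\in[n-1]$ and let $\Sigma$ contain all patterns with at least $t$ zero entries. Suppose
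that no $t$-dimensional subspace of $\RR^n$ is $\Sigma$-free. Is there $\eps>0$ with
$f_\Sigma(m)=O(m^{t-\eps})$?
\end{problem}

For $t=n-1$ the answer is affirmative by Theorem~\ref{thm:main}. In the proof of
Lemma~\ref{lem:Delta} it was important that the slopes of $r-1$ kinds of chains can be
adjusted independently by rescaling the axes. This freedom is not available in general.

\end{document}
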